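\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newcommand{\Z}{\mathbb Z}\newcommand{\R}{\mathbb R}\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}\newcommand{\G}{\mathcal G}\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}\newcommand{\cD}{\mathcal D}\newcommand{\cN}{\mathcal N}
\newcommand{\cZ}{\mathcal Z}\newcommand{\sT}{\mathsf T}\newcommand{\eps}{\varepsilon}
\newcommand{\Loc}{\operatorname{Loc}}\newcommand{\Tay}{\operatorname{Tay}}
\renewcommand{\Re}{\operatorname{Re}}\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\be}{\begin{equation}}\newcommand{\ee}{\end{equation}}

\title{The multinomial tiling model at fixed multiplicity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Kenyon and Pohoata showed that, on a fixed finite graph, the tile counts of the multinomial tiling model become Gaussian as the multiplicity $N$ tends to infinity. We prove a Gaussian field limit in which $N$ is large but \emph{fixed} and the graph grows.

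The result holds in every dimension $d\ge2$. It covers dimers on connected periodic bipartite graphs with arbitrary periodic weights, and periodic tile sets which include the singletons. In particular, uniform dimer covers of a fixed blow-up of $\Z^3$ converge to the divergence-free Gaussian field, and their height function on a fixed blow-up of $\Z^2$ converges to the Gaussian free field.
\end{abstract}

\section{Introduction}

Many random tilings are expected to look Gaussian at large scales. For dominos this is a theorem of Kenyon \cite{Ke}. The phases of periodic planar dimer models are classified in \cite{KOS}, and the free field limit survives the addition of certain nonplanar edges of small weight \cite{GRT}. Free field limits are also known for several other two-dimensional integer height functions \cite{BPR,DKLM,OA}. In three dimensions, bipartite dimers are predicted to be in a \emph{Coulomb phase}, described by a divergence-free Gaussian vector field \cite{HKMS}. There is a large deviation principle \cite{CSW}, but we know of no three-dimensional dimer model for which this Gaussian limit has been proved.

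Kenyon and Pohoata \cite{KP} introduced a tiling model which is tractable on any graph $\G$. Each vertex $v$ is replaced by $N_v$ copies and each edge by a complete bipartite graph, and this \emph{blow-up} is tiled at random by lifts of tiles from a set $T$. Their fluctuation theorem \cite[Theorem 5.1]{KP} says that if $\G$ is fixed and the $N_v$ tend to infinity, then the tile counts become Gaussian, with a covariance given by the tiling laplacian. (See \cite{Ha} for a related limit theorem in statistics.) Kenyon and Wolfram \cite{KW} found limit shapes for dimers by sending first the multiplicity and then the size of the graph to infinity, and asked about finite multiplicities.

At finite multiplicity the saddle point method does not apply. The number of variables grows, while the non-Gaussian part of the weights and the integrality of the tile counts keep a fixed strength at every site. We show that the large scale field is nevertheless exactly Gaussian.

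\subsection{Results}

Our main result is Theorem \ref{main}. For a class of $\Z^d$-periodic tiling problems, $d\ge2$, and every fixed $N\ge N_0$, the tile densities converge to a Gaussian field. This holds on tori of side a power of $2$, at every diverging scale up to the size of the torus, and hence also in infinite volume. The covariance is the long-wavelength limit of that of \cite{KP}, up to a relative correction $O(N^{-1/2})$.

For example, for uniform dimer covers of the $N$-fold blow-up of $\Z^d$, the dimer flow converges to the Gaussian field with spectral density
\be\label{coulomb}
\kappa_N\Big(I-\frac{kk^t}{|k|^2}\Big),\qquad \kappa_N=\frac N{2d}+O(\sqrt N).
\ee
In Section \ref{examples} we show that the statement fails for some periodic tile sets, and that $N_0$ must depend on the weights. Our $N_0$ is not explicit, and the case $N=1$ on $\Z^3$ remains open.

The proof is a self-contained renormalization argument in the style of Brydges and Yau \cite{BY,Br}, and it borrows several ideas. The recursive weights, the growing field radius and the reblocking rule are adapted from Adams, Buchholz, Koteck\'y and M\"uller \cite{ABKM}, who treat real-valued gradient fields. The initial smoothing, and the treatment of a test function as a local perturbation, follow the work of Bauerschmidt, Park and Rodriguez \cite{BPR} on the planar discrete Gaussian model. Polynomial covariance decompositions come from \cite{Ba}, and the use of complex shifts to suppress charges from \cite{FS,DH}. What we add is a way to handle integer flows in any dimension, with non-Gaussian weights, hard constraints and no lattice symmetry.

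\section{Periodic tilings}

Let $\Z^d$, $d\ge2$, act freely on $\G$ and on $T$ with finitely many orbits, and let $T_0$ be the set of tile orbits. A function on tiles is then a field $X:\Z^d\to\R^{T_0}$. We call $\Z^d$-invariant functions \emph{constant}. Let $D$ be the vertex--tile incidence matrix. Fix constant positive integer multiplicities $\alpha$ and constant weights $w>0$ in critical gauge, that is, $Dw=\alpha$.

On the torus $\T_n=\Z^d/n\Z^d$ take multiplicities $N\alpha$ and tile weights $Nw$. By \cite[Theorem 2.1]{KP} the tile counts have the law
\be\label{law}
\Pr(X)\propto\prod_{x\in\T_n}\prod_{t\in T_0}\frac{(Nw_t)^{X_t(x)}}{X_t(x)!},\qquad X\ge0,\quad DX=N\alpha .
\ee
When all tiles have the same size, any positive constant weights can be put in this form by a gauge transformation, provided that $DX=\alpha$ has a strictly positive constant solution \cite[Theorem 3.1]{KP}.

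\subsection{Flux type}

Write $\nabla_i$ for forward differences. Consider fields $y=(J,\psi)$ on $\Z^d$, with $J_1(x),\dots,J_d(x)\in\R^m$ and $\psi(x)\in\R^{m'}$. Call $y$ \emph{divergence-free} if $\sum_i\nabla_iJ_i=0$. A tiling problem is of \emph{flux type} if the following two conditions hold.
\begin{itemize}
\item The equation $DX=\alpha$ has a constant integer solution $X^1$, of any sign.
\item For some $m,m'\ge0$ there is a bijection $\Theta$ from divergence-free fields onto $\ker D$, such that $\Theta$ and its inverse are given by translation-invariant operators of finite range with integer coefficients.
\end{itemize}

\begin{lemma}\label{flux}
A tile set containing all singletons is of flux type, with $m=0$. Dimers on a connected bipartite graph with periodic coloring are of flux type, with $m=1$, after $\Z^d$ is replaced by $s\Z^d$ for some power of two $s$.
\end{lemma}

\begin{proof}
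In the first case let $\psi$ count the non-singleton tiles, and let $X^1$ use only singletons.

For dimers, orient edges from white to black, so that $\ker D$ is the space of divergence-free flows. Since $Dw=\alpha$, the two colors of the quotient graph have equal total multiplicity. So $X^1$ can be found on a spanning tree of the quotient.

Place $\G$ periodically in $\R^d$ and fix a vertex $o$. Repeating a path from $o$ to $o+e_i$ gives a path from $o$ to $o+se_i$ within a distance $\varrho$, independent of $s$, of the segment. Let $Y$ be a finite connected set containing all vertices within $10\varrho$ of $o$, and take $s$ large. For each $i$, add to $Y$ the interior of a minimal piece of the $i$th path joining $Y$ to $Y+se_i$. The resulting set is connected, is disjoint from its nontrivial $s\Z^d$-translates, and is adjacent to its translate by each $se_i$. Add adjacent vertices from missing orbits until it is a fundamental domain.

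Contract a spanning tree of this domain, periodically. This leaves the grid $\Z^d$ with some extra edges, and a divergence-free flow on the contracted graph extends uniquely to the trees. Let $\psi$ be the flow on the extra edges. Let $J$ be the flow on the grid after each extra edge is rerouted along a fixed grid path.
\end{proof}

\subsection{Gaussian fluctuations}

Let $\cZ\subset\R^{T_0}$ be the space of constant solutions of $Dz=0$. The \emph{flux} $\sigma(z)$ is the $J$-component of $\Theta^{-1}z$. For a covariance $\Sigma$ on $\cZ$ and $k\in\R^d$, let $\Sigma(k)$ be the covariance of $z\sim\mathrm N(0,\Sigma)$ conditioned on $\sum_ik_i\sigma_i(z)=0$. Let $\Sigma_\infty$ be the covariance of the Gaussian on $\cZ$ with density proportional to $\exp(-\sum_tz_t^2/2w_t)$. Then $N\Sigma_\infty(k)$ is the long-wavelength limit of the covariance in \cite[Theorem 5.1]{KP}.

\begin{thm}\label{main}
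For a tiling problem of flux type in dimension $d\ge2$ there is an $N_0$ with the following property. For each $N\ge N_0$ there are a vector $\rho_N\in Nw+\cZ$ and a nondegenerate covariance $\Sigma_N$ on $\cZ$, with
$$\rho_N=Nw+O(1),\qquad \Sigma_N=N\Sigma_\infty+O(\sqrt N),$$
such that the following holds as $n\to\infty$ through powers of $2$. For $f\in C_c^\infty(\R^d,\R^{T_0})$ put $\hat f(k)=\int f(x)e^{-2\pi ik\cdot x}dx$ and
$$X(f,R)=R^{-d/2}\sum_{x\in\Z^d}f(x/R)\cdot(X(x)-\rho_N).$$
\begin{enumerate}
\item[(i)] If $R\to\infty$ and $n/R\to\infty$, at any rates, then
$$\log\E e^{X(f,R)}\to\frac12\int_{\R^d}\hat f(k)^*\Sigma_N(k)\hat f(k)\,dk .$$
\item[(ii)] At the scale of the torus,
$$\log\E e^{X(f,n)}=\frac12\sum_{k\in\Z^d\setminus0}\hat f(k)^*\Sigma_N(k)\hat f(k)+\log\E e^{\hat f(0)\cdot z}+o(1).$$
Here $z\sim\mathrm N(0,\Sigma_N)$, conditioned when $d=2$ on $\sigma(z)+n\sigma(\rho_N-NX^1)\in\Z^{2m}$.
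\end{enumerate}
\end{thm}

By linearity in $f$, part (i) gives joint convergence in law and of all moments. Since $n$ may grow arbitrarily fast, it also holds for any infinite-volume limit of these torus measures.

Sections \ref{scales}--\ref{proof} contain the proof. We first fix $\theta<1$ and $\ell$, depending only on the tiling problem. We then choose, in this order, $h$ large, $L$ a large power of $2$, $\Lambda$ large, $\bar\eps$ and $\gamma$ small, and $N_0$ large. Constants $c,C$ do not depend on these later choices, while $C_L$ may depend on $L$. No constant depends on $n$ or on the scale $j$.

\section{Scales}\label{scales}

\subsection{Potentials}

A \emph{potential} is a field $\phi=(A,\psi)$, where $A(x)$ is an antisymmetric $d\times d$ array with entries in $\R^m$. Put $\partial\phi=(J,\psi)$, with $J_i=\sum_l\nabla_lA_{il}$. Up to indexing, $A\mapsto J$ is the boundary map on cubical $2$-chains. Call a finitely supported potential $q$ \emph{closed} if its $A$-part is orthogonal to the boundary of every $3$-cube. This is a local condition. The homology of $\R^d$ and of the torus gives the following facts.
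\begin{enumerate}
\item[(a)] On $\Z^d$ each divergence-free field is of the form $\partial\phi$, with $\phi$ integral if the field is. The same holds on $\T_n$ for fields with $\sum_xJ(x)=0$.
\item[(b)] On $\T_n$, we have $q\perp\ker\partial$ if and only if $q$ is closed and its $A$-part has sum zero.
\item[(c)] On $\Z^d$ with $d\ge3$, every closed $q$ is orthogonal to $\ker\partial$. On $\Z^2$, $\ker\partial$ consists of the constants $(a,0)$, which we denote by $a$.
\end{enumerate}
On $\Z^d$ there is a formula for (a). Let $I_l$ be the inverse of $\nabla_l$ vanishing on $\{x_l=0\}$. Take $A_{21}=I_1J_2-I_2(J_1|_{x_1=0})$, $A_{i1}=I_1J_i$ for $i\ge3$, and $A_{il}=0$ for $i,l\ge2$. Thus, given a box of side $s$, we can choose $A$ linearly in $J$ with
\be\label{poincare}\max_{\rm box}|A|\le 2s\max_{\rm box}|J|.\ee

\subsection{Covariances}

Let $\cE_0(P,y)=\sum_{x\in P}\sum_t(\Theta y)_t(x)^2/w_t$. Write $\cE_0(y)$ for the sum over all $x$, and $\cE_0$ for the corresponding operator. On divergence-free fields $\cE_0(y)\asymp\|y\|^2$. In particular the matrix $\mathsf E$ by which $\cE_0$ acts on constants is positive definite.

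For a small symmetric matrix $S$, to be chosen in Section \ref{tuning}, put $\cE=\cE_0+S$ and $\cL=\partial^*\cE\partial$. The Fourier symbol $\cL(k)$, $k\in[-\pi,\pi]^d$, is comparable to $\partial(k)^*\partial(k)$. So its nonzero eigenvalues lie in an interval $[c|k|^2,\bar\lambda]$. For $\lambda=\bar\lambda\sin^2\vartheta$ define the polynomials
$$G_j(\lambda)=\Big(\frac{\sin L^j\vartheta}{L^j\sin\vartheta}\Big)^{6d},\qquad p_{j+1}(\lambda)=\frac{G_j(\lambda)-G_{j+1}(\lambda)}\lambda\qquad(j\ge0).$$
As $L$ is even, $|\sin Lx|\le L|\sin x\cos x|$. Hence $G_{j+1}\le G_j\cos^2(L^j\vartheta)$, and
\be\label{poly}
p_{j+1}\ge L^{2j}G_j^2/\bar\lambda,\qquad G_j\le C(1+L^{2j}\lambda)^{-3d}.
\ee
Let $\Gamma_j=p_j(\cL)$, and let $\zeta_j$ be independent centered Gaussian potentials with covariances $\Gamma_j$. Put $\ell_j=\ell L^j$. Here $\ell\ge200d$ is a power of $2$ so large that $\Theta$, $\cL$, $\Gamma_j$ and $G_j(\cL)$ have range at most $\ell_j/100$. On $\T_n$ we use only the scales $j\le j_*$, where $j_*$ is maximal with $64\ell_{j_*}\le n$.

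We have $\sum_l\cL\Gamma_l\le1$, and by (\ref{poly})
\be\label{symbol}
\Big\|\sum_{l>j}(\partial\Gamma_l\partial^*)(k)\Big\|\le C(1+\ell_j|k|)^{-6d}.
\ee
So a field $v=\sum_{l>j}\partial\Gamma_l^{1/2}\xi_l$, with $\|\xi\|^2=\sum_l\|\xi_l\|^2<\infty$, satisfies
\be\label{CM}
\cE(v)\le\|\xi\|^2,\qquad \ell_j^{2|\nu|}\|\nabla^\nu v\|^2\le C\|\xi\|^2\qquad(|\nu|\le2d).
\ee
Integrating (\ref{symbol}) over $k$ gives
\be\label{var}
\sum_{l>j}\E|\nabla^\nu\partial\zeta_l(x)|^2\le C\ell_j^{-d-2|\nu|}\qquad(|\nu|\le2d).
\ee

\subsection{Polymers and weights}

We work in parallel on $\Z^d$ and on $\T_n$. On $\T_n$ the real potential $\phi$ ranges over a \emph{sector}. This is the set of periodic potentials translated by a fixed potential with linear $A$ and constant $\psi$. All perturbations of $\phi$ are periodic. Let $u$ minimize $\cE$ among the fields $\partial\phi$ of the sector. It is constant, and is $\cE$-orthogonal to $\partial$ of any periodic potential. On $\Z^d$ put $u=0$.

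A \emph{$j$-block} is a translate of $[0,\ell_j)^d$ by $\ell_j\Z^d$. A \emph{$j$-polymer} $P$ is a finite union of $j$-blocks, and $|P|$ is their number. Blocks which share even a corner are said to touch; this defines connectedness. Let $P^*$ be the $\ell_j/4$-neighborhood of $P$ in the sup metric. For a $(j+1)$-polymer $U$, let $U^+$ be the $j$-polymer obtained by adding $2^{d+2}$ layers of $j$-blocks. Since $L$ is large, $U^*$ contains the $2\ell_j$-neighborhood of $U^+$.

With $h_j=h+j$, define
\begin{align*}
|y|_{j,P}&=h_j^{-1}\max_{|\nu|\le d}\ \max_{x\in P^*}\ \ell_j^{d/2+|\nu|}|\nabla^\nu y(x)|,\\
\cN_j(P,y)&=\sum_{B\subset P}\ \sum_{x\in B^*}\ \sum_{|\nu|\le2d}\ell_j^{2|\nu|}|\nabla^\nu y(x)|^2,\qquad M_j=h_j^{-2}\cN_j,
\end{align*}
where $B$ runs over $j$-blocks. The one-dimensional Sobolev inequality, applied in each coordinate, gives $|y|_{j,B}^2\le CM_j(B,y)$. The \emph{weights} are
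\begin{align*}
W_0(P,y)&=\tfrac\theta2\cE_0(P,y)+M_0(P,y),\\
W_j^+(P,y)&=\sup_\xi\big[W_j(P,y+\partial\Gamma_{j+1}^{1/2}\xi)-\tfrac12\|\xi\|^2\big],\\
W_{j+1}(U,y)&=W_j^+(U^+,y)+M_{j+1}(U,y).
\end{align*}
They increase with the polymer, and $W_j(P)+M_j(Q)\le W_j(P\cup Q)$ for disjoint $P,Q$.

\begin{lemma}\label{weights}
For $h$ large and $S$ small, the weights are finite nonnegative quadratic forms, and $W_j$ is additive over nontouching polymers. There is a $\theta_1<1$ such that, for $v$ as in (\ref{CM}),
\be\label{stab}
W_j(P,y+u+v)\le C\cN_j(P,y)+\tfrac{\theta_1}2\big(\cE(u)+\|\xi\|^2\big).
\ee
Moreover
\be\label{gauss}\E e^{W_j(P,y+\partial\zeta_{j+1})}\le C^{|P|}e^{W_j^+(P,y)}.\ee
The same holds if all scales $l>j$ are included in both the expectation and the supremum.
\end{lemma}

\begin{proof}
Put $P_j=P$, $P_i=P_{i+1}^+$ and $y_i=u+\sum_{l>i}\partial\Gamma_l^{1/2}\xi_l$. Let
$$\mathcal Q(y_0,\dots,y_j)=\tfrac\theta2\cE_0(P_0,y_0)+\sum_{i\le j}M_i(P_i,y_i).$$
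The left side of (\ref{stab}) is the supremum over $\xi_1,\dots,\xi_j$ of $\mathcal Q(y+y_0,\dots,y+y_j)-\frac12\sum_{l\le j}\|\xi_l\|^2$. By (\ref{CM}),
$$\mathcal Q(y_0,\dots,y_j)\le\Big(\frac\theta2+C\|S\|+C\sum_ih_i^{-2}\Big)\Big(\cE(u)+\sum_{l\ge1}\|\xi_l\|^2\Big),$$
and the first factor can be made less than $(1+\theta)/4$. Since $P_i^*\subset P^*$, we also have $\mathcal Q(y,\dots,y)\le C\cN_j(P,y)$. Now (\ref{stab}) follows from $\mathcal Q(a+b)\le(1+\delta)\mathcal Q(a)+(1+\delta^{-1})\mathcal Q(b)$ with $\delta$ small. The same argument applies with $u$ replaced by $0$.

Let $\mathsf W$ be the finite rank operator of the form $\xi\mapsto2W_j(P,\partial\Gamma_{j+1}^{1/2}\xi)$. Completing the square, the left side of (\ref{gauss}) equals $\det(1-\mathsf W)^{-1/2}e^{W_j^+(P,y)}$. By (\ref{stab}) we have $\|\mathsf W\|\le\theta_1$, and by (\ref{stab}) and (\ref{var}) we have $\operatorname{tr}\mathsf W\le C|P|$. This proves (\ref{gauss}) and its variant.

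If $U$ and $V$ do not touch, then $\zeta_{j+1}$ is independent on $U^*$ and $V^*$. The determinant formula then shows that $W_j^+$ is additive over $U^+$ and $V^+$ if $W_j$ is. Additivity follows by induction.
\end{proof}

\subsection{Norms}

Let $\cD_j(P)$ be the convex set of complex potentials $\chi=(A,\psi)$ such that
$$|\partial\chi|_{j,P}<1\qquad\text{and}\qquad|\Im A|<h_j\ell_j^{1-d/2}\ \text{ on }P^*,$$
the latter in each coordinate. It places no bound on $\Re A$ itself. We consider functions $F$ which depend only on the potential in $P^*$, are real on real potentials, and are holomorphic on the tube of points $\phi+\chi$ with $\phi$ real and $\chi\in\cD_j(P)$. Put
$$\|F\|_{j,P}=\sup_{\phi,\chi}|F(\phi+\chi)|e^{-W_j(P,\partial\phi)}.$$
An \emph{activity} is a family $K(P)$ of such functions which is multiplicative over connected components, with $K(\emptyset)=1$. Its norm is
$$\|K\|_j=\sup_{P\ne\emptyset\text{ connected}}\Lambda^{|P|-1}\|K(P)\|_{j,P}.$$

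\begin{lemma}\label{integrate}
Let $P\subset U^+$, and let $\upsilon$ be a real potential with $|\partial\upsilon|_{j,P}\le1/4$. Then $F^+(\phi):=\E F(\phi+\upsilon+\zeta_{j+1})$ extends holomorphically, with
$$|F^+(\phi+\chi)|\le C^{|P|}\|F\|_{j,P}\,e^{W_j^+(P,\partial\phi)},$$
to $\chi\in\frac12\cD_j(P)$ and to $\chi\in\cD_{j+1}(U)$. In the latter case, if $d=2$, one may add to $\chi$ any constant $a$ with $|\Im a|\le1$.
\end{lemma}

\begin{proof}
For $\chi\in\frac12\cD_j(P)$ we have $\chi+\upsilon\in\cD_j(P)$, and (\ref{gauss}) applies. If $d\ge3$ then $\cD_{j+1}(U)\subset\frac12\cD_j(P)$, so we are done.

Let $d=2$ and $\chi=(A,\psi)\in\cD_{j+1}(U)$. Let $\eta_0$ equal $(3\Im A/h_{j+1},0)$ within distance $\ell_j$ of $P$ and zero elsewhere. Put $\eta=G_j(\cL)\eta_0$. By (\ref{poly}), $\eta=\Gamma_{j+1}^{1/2}\xi_0$ with $\|\xi_0\|^2\le C|P|$.

In two dimensions $\cL(k)$ is invertible for $k\ne0$. So by (\ref{poly}) the symbols of $G_j(\cL)$ and of $\ell_j^{1+|\nu|}\nabla^\nu\partial G_j(\cL)$, $|\nu|\le2$, have integral $O(\ell_j^{-2})$ in norm. These operators have range less than $\ell_j/2$, so they are uniformly bounded in the sup norm. Also $G_j(\cL)$ fixes the constants $a$, and $\eta_0$ oscillates by at most $C/L$ within $\ell_j/2$ of any point of $P^*$. Hence $|\eta-\eta_0|\le1$ on $P^*$, and $|\partial\eta|_{j,P}\le1/4$.

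On $P^*$, the imaginary part of the $A$-component of $\chi+a-i\eta$ is therefore less than $(h_{j+1}-3)+1+1=h_j$. So $\chi+a+\upsilon-i\eta\in\cD_j(P)$. Write $\zeta_{j+1}=\Gamma_{j+1}^{1/2}\xi$ with $\xi$ a white noise. The identity
$$F^+(\phi)=\E\big[F(\phi+\upsilon+\zeta_{j+1}-t\eta)\,e^{t\ip{\xi_0}\xi-t^2\|\xi_0\|^2/2}\big]$$
holds for real $t$, and by analyticity for $t=i$. At $t=i$ the right side is holomorphic on a convex tube containing the real potentials and $\phi+\chi+a$, and (\ref{gauss}) gives the bound. The extensions obtained from different $\eta$ agree on real potentials, hence on the intersections of their tubes.
\end{proof}

\section{Smoothing}

Write $X=Nw+\sqrt N\,\Theta y$, and let $\bar Y=\Theta^{-1}(w-X^1)$. Then $X$ is an integer solution of $DX=N\alpha$ exactly when $N\bar Y+\sqrt Ny$ is an integer divergence-free field. A nonnegative solution has entries at most $N\max\alpha$. So by Lemma \ref{interp} in the appendix, the weight (\ref{law}), extended by zero to all integer solutions, is proportional to
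\be\label{weight}
e^{-\cE_0(y)/2}\,\Omega(y),\qquad\Omega(y)=\prod_{x,t}\big(1+\omega_t((\Theta y)_t(x))\big).
\ee
Here the $\omega_t$ are entire and, for some $\theta_0<1$,
\be\label{omega}
|\omega_t(z)|\le CN^{-1/2}\exp\big(\theta_0(\Re z)^2/2w_t+C(\Im z)^2\big).
\ee
We fix $\theta\in(\theta_0,1)$.

\subsection{Poisson summation}

The admissible $y$ fall into classes according to the flux of $N\bar Y+\sqrt Ny$ through the coordinate hyperplanes of $\T_n$. This flux ranges over $\Z^{md}$. By (a), each class is a translate of the lattice $N^{-1/2}\partial\{\text{integer periodic potentials}\}$, and spans one sector. Choose $\phi_1$ in the sector with $\partial\phi_1$ admissible. For closed integer $q$ put
$$\mathrm e_q(\phi)=\exp(2\pi i\sqrt N\ip q{\phi-\phi_1}).$$
By (b), the dual lattice consists of those $q$ whose $A$-part has sum zero.

On $\Z^d$ put $\mathrm e_q(\phi)=\exp(2\pi i\sqrt N\ip q{\phi+\phi_*})$, where $\phi_*$ has linear $A$ and $\partial\phi_*=\sqrt N\bar Y$. By (a), $\sqrt N(\phi_1+\phi_*)$ is integral modulo $\ker\partial$. When $d=2$ we add a constant to $\phi_1$ to make it integral. By (c), the two definitions of $\mathrm e_q$ then agree in every dimension when $q$ is supported in a box of side $n/2$.

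Let $\cL_0=\partial^*\cE_0\partial$, and let $\zeta_0$ be Gaussian with covariance $\Gamma_0=\gamma(2-\gamma\cL_0)$. Thus $\gamma\le\Gamma_0\le2\gamma$. Define
$$\Phi=(1-\gamma\cL_0)\phi+\zeta_0,\qquad \mathcal F(\phi)=\sum_{q\text{ closed}}\E\big[\mathrm e_q(\Phi)\,\Omega(\partial\Phi)\big].$$
Let $\bar{\mathcal F}$ be the average of $\mathcal F(\phi+a)$ over constants $a$ with entries in $[0,N^{-1/2}]$. The average keeps exactly the $q$ in the dual lattice, so $\bar{\mathcal F}$ is a function of $y=\partial\phi$.

We have $\partial\Phi=\sT y+\partial\zeta_0$, where $\sT=1-\gamma\partial\partial^*\cE_0$. Since $(1-\gamma\cL_0)^2+\cL_0\Gamma_0=1$, this is a reversible Markov step for the Gaussian $e^{-\cE_0/2}$ on each sector. Poisson summation and reversibility therefore give, for any real field $g$,
\be\label{smooth}
\sum_{y}e^{\ip{\sT^*g}y-\cE_0(y)/2}\,\Omega(y)
=C_n\,e^{-\ip g{\partial\Gamma_0\partial^*g}/2}\int e^{\ip gy-\cE_0(y)/2}\bar{\mathcal F}(y)\,dy .
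\ee
The sum is over one class, the integral is over its sector, and $C_n$ does not depend on the class. The summand is a Schwartz function by (\ref{omega}), and the proof below justifies the exchange of sum and integral.

\subsection{The initial activity}

Expand the product $\Omega$ in $\mathcal F$. Assign each term to the smallest $0$-polymer containing the support of $q$ and the sites of the chosen factors $\omega_t$. This gives $\mathcal F=\sum_PK_{\rm in}(P)$. It is an activity because closedness is local and $\Gamma_0$ has finite range; it is real by the symmetry $q\mapsto-q$. The same formula defines $K_{\rm in}$ on $\Z^d$.

\begin{lemma}\label{initial}
For $\gamma$ small and $N$ large there is a $C'$, independent of $N$, such that for real $\phi$, $y=\partial\phi$ and $\chi\in2\cD_0(P)$,
$$|K_{\rm in}(P,\phi+\chi)|\le(C'N^{-1/2})^{|P|}\exp\big(\tfrac\theta2\cE_0(P,y)+\tfrac12M_0(P,y)\big).$$
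\end{lemma}

\begin{proof}
In the term indexed by $q$, shift $\zeta_0$ by $2\pi i\sqrt N\Gamma_0q$. This replaces $e^{2\pi i\sqrt N\ip q{\zeta_0}}$ by a factor at most $e^{-2\pi^2N\gamma\|q\|^2}$. The imaginary parts in (\ref{omega}) cost at most $\exp(CN\gamma^2\|q\|^2+Ch^2|P|)$. The rest of $\mathrm e_q$ costs at most $\exp(Ch\sqrt N\|q\|^2)$, since $q$ is integral. So the net dependence on $q$ is at most $e^{-\gamma N\|q\|^2}$.

Since $\theta_0<\theta$, the real parts in (\ref{omega}) contribute an exponent at most
$$\tfrac\theta2\cE_0(P,y)+C\gamma^2\cN_0(P,y)+C\cE_0(P,\partial\zeta_0)+Ch^2|P|.$$
For $\gamma$ small the second term is at most $\frac12M_0(P,y)$, and the exponential of the third has mean at most $2^{|P|}$. Finally, each block of $P$ contains a nonzero entry of $q$ or a factor $\omega_t$. Summing over these choices gives $O(N^{-1/2})$ per block.
\end{proof}

Call a function of the potential on a box of $\Z^d$ \emph{invariant} if it is unchanged by adding real elements of $\ker\partial$ (for $d\ge3$), or constants $a\in N^{-1/2}\Z^m$ (for $d=2$). By (c), $K_{\rm in}$ is invariant on $\Z^d$. A translation by $\ell\Z^d$ changes it only by a constant shift of $A$.

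\section{Renormalization}

\subsection{Local parts}

Let $r=\lfloor d/2\rfloor$, and let $\Tay_xy=\sum_{|\nu|\le r}\binom{\cdot}{\nu}\nabla^\nu y(x)$ be the Newton polynomial of $y(x+\cdot)$. It is divergence-free if $y$ is. A \emph{Hamiltonian} is an expression
$$H(P,y)=\sum_{x\in P}\Big(c_H+\mu_H(\Tay_xy)+\tfrac12y(x)\cdot S_Hy(x)\Big),$$
where $c_H$ is real, $S_H$ is real symmetric, and $\mu_H$ is a real linear form on divergence-free polynomials of degree at most $r$. We evaluate it at $y=\partial\phi$. Put
$$\|H\|_j=\ell_j^d|c_H|+\ell_j^d\sup\big\{|\mu_H(p)|:|\nabla^\nu p(0)|\le h_j\ell_j^{-d/2-|\nu|}\text{ for all }\nu\big\}+h_j^2\|S_H\|.$$
Let $\E_jH=\E H(\cdot+\partial\zeta_{j+1})$, which differs from $H$ only in $c_H$. Using $r\le d/2$, the bound (\ref{var}) and the largeness of $h$, we get
\be\label{H}
\begin{gathered}
|H(B,y)|\le C\|H\|_j(1+|y|_{j,B})^2,\\
\|H\|_j\le\|H\|_{j+1},\qquad\|\E_j^{\pm1}H\|_j\le2\|H\|_j.
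\end{gathered}
\ee

The \emph{neutral part} $F^0$ of an invariant function $F$ is $F$ itself if $d\ge3$, and its average over real constants $a$ if $d=2$. It is a function of the divergence-free field $y$.

\begin{lemma}\label{loc}
Let $B$ be a $j$-block inside a $(j+1)$-block $U$. Let $F$ be an invariant function on $B^*$, with $|F(\phi+\chi)|\le e^{W_j^+(B,\partial\phi)}$ for all the $\chi$ in Lemma \ref{integrate}. There is a Hamiltonian $\Loc F$, linear in $F^0$ and unchanged when $B$ and $F^0$ are translated together, such that $\|\Loc F\|_j\le C$ and
\begin{align*}
\|F-(\Loc F)(B)\|_{j+1,U}&\le C(L^{-d-1/2}+e^{-\sqrt N}),\\
\|F-F^0(0)\|_{j+1,U}&\le C(L^{-1}+e^{-\sqrt N}).
\end{align*}
\end{lemma}

\begin{proof}
For $d=2$, the function $a\mapsto F(\phi+\chi+a)$ has period $N^{-1/2}$ in each variable and is bounded for $|\Im a|\le1$. Its Fourier series gives $\|F-F^0\|_{j+1,U}\le Ce^{-\sqrt N}$. It remains to treat $F^0$. By (\ref{poincare}),
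\be\label{F0}|F^0(y+y')|\le e^{W_j^+(B,y)}\ee
for divergence-free $y,y'$ with $y$ real and $|y'|_{j,B}<c$. So the first two derivatives $F_1,F_2$ of $F^0$ at $0$ are bounded by $C$ in the seminorm $|\cdot|_{j,B}$.

Put the corner of $B$ at $0$. The averaging operator $\mathrm{Av}\,p=\ell_j^{-d}\sum_{x\in B}p(x+\cdot)$ is bounded and unipotent on divergence-free polynomials of degree at most $r$. So it has a bounded inverse. Define $H=\Loc F$ by
$$c_H=\ell_j^{-d}F^0(0),\qquad\mu_H=\ell_j^{-d}F_1\circ\mathrm{Av}^{-1},\qquad S_H=\ell_j^{-d}F_2|_{\rm constants}.$$
Then $\|H\|_j\le C$, and the linear part of $H(B)$ agrees with $F_1$ on those polynomials.

Let $z=\partial\phi+\partial\chi$ with $\chi\in\cD_{j+1}(U)$, and let $\varrho=1+M_{j+1}(U,\partial\phi)^{1/2}$. Then $|z|_{j+1,U}\le C\varrho$. Summing differences along paths in $B^*$ gives, for $x\in B$,
\begin{gather*}
|z|_{j,B}\le C\varrho L^{-d/2},\qquad|z-z(x)|_{j,B}\le C\varrho L^{-d/2-1},\\
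|z-\Tay_0z|_{j,B}\le C\varrho L^{-d/2-r-1}.
\end{gather*}
Hence the linear parts of $F^0$ and $H(B)$ differ at $z$ by at most $C\varrho L^{-d-1/2}$, and their quadratic parts differ by at most $C\varrho^2L^{-d-1}$.

We have $|\partial\chi|_{j,B}\le2L^{-d/2}$. So by (\ref{F0}), $t\mapsto F^0(tz)$ is holomorphic and bounded by $e^{W_j^+(B,\partial\phi)}$ within distance $cL^{d/2}/\varrho$ of $[0,1]$. By Cauchy's estimate, its Taylor remainders of order one and three at $t=1$ are at most $C\varrho L^{-d/2}$ and $C\varrho^3L^{-3d/2}$ times this bound. Both claims follow, since $\varrho^3e^{W_j^+(B)}\le Ce^{W_{j+1}(U)}$.
\end{proof}

\subsection{One step}

On $\T_n$, a Hamiltonian and an activity at scale $j$ define the function
$$Z(H,K)=\sum_Pe^{H(\T_n\setminus P)}K(P).$$
We now rewrite $Z(H,K)^+$ in the same form at scale $j+1$. Let $\upsilon$ be real, with $|\partial\upsilon|_{j,B}\le1/4$ for all $B$, and declare at most $8^d$ blocks \emph{exceptional}. Identifying a block of $\T_n$ with a lift, assume that
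\begin{quote}
$(*)$ every $K(B)$ is invariant; for nonexceptional $B$, $\upsilon$ vanishes on $B^*$ and $\Loc(K(B)^+)$ is one and the same Hamiltonian, denoted $\Loc_jK$.
\end{quote}
By Lemmas \ref{integrate} and \ref{loc}, $\|\Loc_jK\|_j\le C_1\|K\|_j$, with $C_1$ independent of $L$. Put
$$H'=\E_jH+\Loc_jK,\qquad F_B=(K(B)+H(B))^+-H'(B).$$
Let $\delta_B=F_B^0(0)$ for exceptional $B$ and $\delta_B=0$ otherwise. Put $\tilde H(P)=H'(P)+\sum_{B\subset P}\delta_B$.

To each connected $j$-polymer $P$ we assign a connected $(j+1)$-polymer $\pi(P)$. If $|P|\le2^{d+2}$, it is the $(j+1)$-block containing the lexicographically first block of (a lift of) $P$. Otherwise it is the union of the $(j+1)$-blocks meeting $P$. Then
\be\label{pi}P\subset\pi(P)^+,\qquad|\pi(P)|\le(|P|+1)/2.\ee
Indeed, $P$ is covered by a walk through at most $2|P|$ blocks, and any $L$ consecutive blocks of the walk meet at most $2^d$ large blocks. So in the second case $|\pi(P)|\le2^d(1+2|P|/L)\le|P|/2$.

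In $Z(H,K)^+$, write each factor $e^{H(B)}$ as $e^{\tilde H(B)}+(e^{H(B)}-1)+(1-e^{\tilde H(B)})$. Here $H$ is evaluated at $\phi+\upsilon+\zeta_{j+1}$ and $\tilde H$ at $\phi$. The expansion is indexed by disjoint polymers $P,Q,Q'$. The \emph{pieces} of a term are the components of $P$ and the blocks of $Q\cup Q'$. Define
\be\label{Kprime}
K'(U)=\sum e^{H'(U)-\tilde H(P\cup Q\cup Q')}\prod_{B\subset Q'}(1-e^{\tilde H(B)})\ \Big(K(P)\prod_{B\subset Q}(e^{H(B)}-1)\Big)^+,
\ee
summing over the triples for which $U$ is the union of the images of the pieces under $\pi$. Pieces belonging to different components of $U$ are farther apart than the range of $\Gamma_{j+1}$, even after passing to their neighborhoods. So $K'$ is an activity, and
\be\label{step}Z(H,K)^+=e^{\sum_B\delta_B}Z(H',K').\ee
Formula (\ref{Kprime}) also makes sense on $\Z^d$. It preserves invariance, and $K'(U)$ involves only data inside $U^*$.

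\begin{lemma}\label{contract}
Assume $(*)$. If $\eps\le\bar\eps$, $\|K\|_j\le\eps$ and $\|H\|_j\le4C_1\eps$, then $\|K'\|_{j+1}\le\eps/4$ and $\sum_B|\delta_B|\le C\eps$.
\end{lemma}

\begin{proof}
We have $\|H'\|_j\le C\eps$. By (\ref{H}) and Lemma \ref{integrate}, each $F_B/C\eps$ satisfies the hypothesis of Lemma \ref{loc}. In particular $|\delta_B|\le C\eps$.

Let $U$ be connected, and consider a term of (\ref{Kprime}) with $n_1$ pieces and $n_2$ blocks in all. By (\ref{pi}), $|U|\le(n_1+n_2)/2\le n_2$. Each block $B\subset U^+$ lies in $V^+$ for some $(j+1)$-block $V\subset U$. On the tube for $U$, (\ref{H}) gives
$$|H'(B)|+|\tilde H(B)|\le C\eps(1+M_{j+1}(V)).$$
So, for $\eps$ small in terms of $L$, the factors outside the expectation are together at most $(C_L\eps)^{|Q'|}e^{|U|+M_{j+1}(U)}$. Inside the expectation we use $|e^{H(B)}-1|\le C\eps e^{M_j(B)}$, the additivity of $W_j$, and Lemma \ref{integrate}. As $W_j^+(P\cup Q)+M_{j+1}(U)\le W_{j+1}(U)$, the term has norm at most $C_L^{n_2}\eps^{n_1}\Lambda^{n_1-n_2}$.

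There are at most $4^{|U^+|}\le C_L^{|U|}$ terms. So those with $n_2\ge2$ contribute to $\Lambda^{|U|-1}\|K'(U)\|_{j+1,U}$ at most
$$\max_{n_2\ge2,\ 1\le n_1\le n_2}\Lambda^{-1}(C_L\Lambda\eps)^{n_1}(C_L\Lambda^{-1/2})^{n_2-n_1}\le C_L^2(\Lambda\eps+\Lambda^{-1/2})\eps .$$

Terms with $n_2=1$ occur only when $U$ is one block. Expanding the exponentials to first order, with the same bounds, their sum is $\sum_{B\subset U}(F_B-\delta_B)$ up to an error of norm $C_L\eps^2$. For nonexceptional $B$ we have $F_B=K(B)^+-(\Loc K(B)^+)(B)$, and we apply the first bound of Lemma \ref{loc}. For exceptional $B$ we apply the second. Altogether
$$\|K'\|_{j+1}\le\big(CL^{-1/2}+CL^de^{-\sqrt N}+C_L\Lambda^{-1/2}+C_L\Lambda\eps\big)\eps.$$
This is at most $\eps/4$ by the order in which the constants are chosen.
\end{proof}

\subsection{Choosing the Gaussian}\label{tuning}

Let $\eps_j=2C'N^{-1/2}4^{-j}$. Consider sequences of Hamiltonians $(H_j)_{j\ge0}$ with $\|H_j\|_j\le4C_1\eps_j$. They form a compact convex set in the product topology. Given such a sequence, put
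$$S=S_{H_0},\qquad b=-\mathsf E^{-1}\mu_{H_0}|_{\rm constants},\qquad K_0(P,\phi)=e^{H_0(P,\partial\phi)}K_{\rm in}(P,\phi+\beta).$$
Here $\beta$ has linear $A$, depends linearly on $b$, and satisfies $\partial\beta=b$. Both $S$ and $b$ are $O(N^{-1/2})$, so $\beta\in\cD_0(P)$. Lemma \ref{initial} gives $\|K_0\|_0\le\eps_0$ for $N$ large, on $\Z^d$ and in every sector.

On $\Z^d$, let $K_{j+1}$ be the activity (\ref{Kprime}) obtained from $(H_j,K_j)$, with $\upsilon=0$ and no exceptional blocks. By induction, a translation by $\ell_j\Z^d$ changes $K_j$ only by a constant shift of $A$. This does not affect neutral parts, so $(*)$ holds. By Lemma \ref{contract}, $\|K_j\|_j\le\eps_j$ for all $j$.

Now map $(H_j)$ to the sequence $\E_j^{-1}(H_{j+1}-\Loc_jK_j)$. By (\ref{H}) its $j$th term has norm at most $2(4C_1\eps_{j+1}+C_1\eps_j)=4C_1\eps_j$. The map is continuous. Indeed, $K_j(P)$ is built from finitely many finite-dimensional Gaussian integrals, whose covariances vary continuously and whose integrands are uniformly integrable because $\theta_1<1$. Vitali's theorem then gives continuity of the Taylor coefficients.

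By the Schauder--Tychonoff theorem there is a fixed point, and we use it from now on. It does not depend on $n$, and it satisfies
\be\label{fixed}H_{j+1}=\E_jH_j+\Loc_jK_j\qquad(j\ge0).\ee

\section{The scaling limit}\label{proof}

We now prove Theorem \ref{main}. In this section constants may depend on $L$, $N$ and the test function, but not on $R$, $n$ or the sector.

\subsection{Test fields}

Let $R\le n$. Let $g$ be the periodization of a field supported in $\{|x|\le CR\}$ and satisfying $|\nabla^\nu g|\le C_\nu R^{-d/2-|\nu|}$ for all $\nu$. Its discrete Fourier transform obeys $|\hat g(k)|\le CR^{d/2}(1+R|k|)^{-6d}$. Let $i$ be the first scale for which the support lies in $\{|x|\le\ell_i\}$, or $j_*$ if that is smaller. Then $\ell_i\asymp R$.

Write $\cL^{-1}$ for the pseudo-inverse, and split $\cL^{-1}\partial^*g=\sum_{j\le j_*}\upsilon_j$ as follows. For $j<j_*$ put
$$\upsilon_j=0\quad(j<i),\qquad\upsilon_i=(\Gamma_1+\dots+\Gamma_i)\partial^*g,\qquad\upsilon_j=\Gamma_j\partial^*g\quad(j>i),$$
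and let $\upsilon_{j_*}$ be the remainder. By (\ref{symbol}) and the bound on $\hat g$,
\be\label{ups}|\nabla^\nu\partial\upsilon_j|\le C\ell_j^{-d/2-|\nu|}\qquad(|\nu|\le2d).\ee
So for $j\ge i$ and $R$ large, $|\partial\upsilon_j|_{j,B}\le C/h_j\le1/4$. For $i\le j<j_*$, the potential $\upsilon_j$ is supported within $2\ell_j$ of the origin. At these scales we declare the blocks within $3\ell_j$ of the origin exceptional.

\subsection{Integration in one sector}

Replace $y$ by $y+b$ in the integral in (\ref{smooth}), and let $u$ be the minimizer in the shifted sector. Differences of $y$ have sum zero on $\T_n$. So the choice of $S$ and $b$ gives
$$e^{-\cE_0(y+b)/2}\mathcal F(\phi+\beta)=C_n'\,e^{-\cE(y)/2}Z(H_0,K_0)(\phi).$$
Put $\mathcal C=\partial\cL^{-1}\partial^*$ and complete the square. Up to a factor independent of $g$ and of the sector, the integral is
\be\label{sector}
e^{\ip g{b+u}-\cE(u)/2+\ip g{\mathcal Cg}/2}\ \E\,Z(H_0,K_0)\Big(\phi_u+a+\sum_{j\le j_*}\upsilon_j+\sum_{j=1}^{j_*}\zeta_j+\zeta_>\Big).
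\ee
Here $\partial\phi_u=u$, the constant $a$ is uniform as in the definition of $\bar{\mathcal F}$, and $\zeta_>$ has covariance $G_{j_*}(\cL)\cL^{-1}$. The components of the $\zeta_j$ in $\ker\partial$ have no effect, because of the average over $a$.

Apply (\ref{step}) with $\upsilon=\upsilon_j$, for $j=0,\dots,j_*-1$. The initial activities on $\T_n$ and on $\Z^d$ agree on polymers contained in a box of side $n/2$, and each step is local. So, by induction, every $K_j(B)$ is invariant, and for nonexceptional $B$ it equals the activity constructed on $\Z^d$. Thus $(*)$ holds, and by (\ref{fixed}) the successive Hamiltonians are the $H_j$. Lemma \ref{contract} gives $\|K_j\|_j\le\eps_j$ on the torus, and the constants $\delta_B$ from all steps sum to $O(\eps_i)$.

There are boundedly many $j_*$-blocks, so $|Z(H_{j_*},K_{j_*})-1|\le C\eps_{j_*}e^{W_{j_*}(\T_n)}$. By (\ref{ups}), $\cN_{j_*}(\T_n,\partial\upsilon_{j_*})\le C$. Lemma \ref{weights} now shows that the expectation in (\ref{sector}) equals
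\be\label{error}e^{O(\eps_i)}\big(1+O(\eps_{j_*})e^{\theta_1\cE(u)/2}\big).\ee

\subsection{Summing over sectors}

As the sector varies, $n^{d/2}u$ runs over a translate of $n^{1-d/2}$ times a fixed lattice, within the span of that lattice. Also $\cE(u)$ is a fixed positive definite form in $n^{d/2}u$, and $|\ip gu|\le Cn^{d/2}|u|$. Since $\theta_1<1$ and $n^{1-d/2}\le1$, the errors in (\ref{error}) sum to a relative error $o(1)$ as $R\to\infty$. Summing (\ref{smooth}) over sectors and dividing by the case $g=0$, we obtain under the tiling measure
\be\label{final}
\E e^{\ip{\sT^*g}y-\ip gb}=(1+o(1))\,e^{\ip g{(\mathcal C-\partial\Gamma_0\partial^*)g}/2}\ \frac{\sum_ue^{\ip gu-\cE(u)/2}}{\sum_ue^{-\cE(u)/2}}.
\ee

It remains to undo the smoothing. Let $\sT_0$ and $\Xi$ be the symbols of $\sT$ and $\partial\Gamma_0\partial^*$ at $k=0$. Put $\Sigma^0=(\mathsf E+S)^{-1}$, and define $\Sigma'$, $\rho_N$ and $\Sigma_N$ by
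\be\label{deconv}
\sT_0\Sigma'\sT_0^*+\Xi=\Sigma^0,\qquad\rho_N=Nw+\sqrt N\,\Theta\sT_0^{-1}b,\qquad\Sigma_N=N\Theta\Sigma'\Theta^*.
\ee
Direct substitution shows that $\Sigma'=\mathsf E^{-1}$ when $S=0$. Since $S$ and $b$ are $O(N^{-1/2})$ uniformly in $N$, this gives the stated estimates for $\rho_N$ and $\Sigma_N$.

We have $X(f,R)=\ip{f'}{y-\sT_0^{-1}b}$, where $f'$ is the periodization of $\sqrt N R^{-d/2}\Theta^*f(\cdot/R)$. Take
$$g=\sum_{l=0}^d\big(1-(\sT_0^*)^{-1}\sT^*\big)^l(\sT_0^*)^{-1}f'.$$
The operator in parentheses has finite range and kills constants, so each application gains a factor $1/R$. Hence $\sT^*g-f'$ has $\ell^1$ norm $O(R^{-d/2-1})$. For tilings $y$ is uniformly bounded, since $X$ is. So the left side of (\ref{final}) is $(1+o(1))\E e^{X(f,R)}$.

For $k\ne0$, $\mathcal C(k)$ is the covariance of the Gaussian with energy $\cE(k)$ on the subspace $\sum_l(e^{ik_l}-1)J_l=0$. It is bounded, and up to $O(|k|)$ it is $\Sigma^0$ conditioned on $k\cdot J=0$. At $k=0$, under $\mathrm N(0,\Sigma^0)$ and given $J$, the conditional covariance is $\mathcal C(0)$ and the conditional mean is $n^{d/2}u$. The density of $J$ is proportional to $e^{-\cE(u)/2}$. So $\mathcal C(0)$ and the ratio in (\ref{final}) together give the Laplace transform of $\mathrm N(0,\Sigma^0)$ conditioned on $J$ lying in its lattice translate.

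The matrix $\sT_0$ leaves the $J$-component unchanged, and $\Xi$ is supported on the $\psi$-components. Therefore the first relation in (\ref{deconv}), read as an identity in law, persists under any conditioning on $J$. This converts each conditioned $\Sigma^0$ in (\ref{final}) into the corresponding conditioned $\Sigma'$, tested against $\sT_0^*\hat g$. Finally,
$$R^{-d/2}\sT_0^*\hat g(2\pi k/R)\to\sqrt N\,\Theta^*\hat f(k),$$
with the uniform bound $C(1+|k|)^{-6d}$.

If $n/R\to\infty$, the zero mode contributes $o(1)$ and the other modes form a Riemann sum. This proves (i). If $R=n$, dominated convergence gives the sum in (ii). The conditioning on the zero mode expresses integrality of the flux:
$$n^{d/2-1}\sigma(z)+n^{d-1}\sigma(\rho_N-NX^1)\in\Z^{md}.$$
For $d=2$ this is the stated condition. For $d\ge3$ its mesh tends to zero, and it disappears in the limit. \qed

\section{Examples}\label{examples}

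\subsection{Dimers on $\Z^d$}

Take uniform weights and $\alpha=1$, so that (\ref{law}) comes from a uniform perfect matching of the $N$-fold blow-up. By symmetry $\rho_N=N/2d$ on every edge. The dimer flow is $(-1)^{x_1+\dots+x_d}(X_{x,x+e_i}-N/2d)$, and on $\cZ$ its average is proportional to $\sigma$. The limit law determines the inverse covariance of $\sigma(z)$ on each hyperplane $k^\perp$. This form therefore has cubic symmetry, so it is scalar. This proves (\ref{coulomb}).

For $d=2$ the flow is the rotated gradient of the height function, which thus converges, modulo constants, to $\sqrt{\kappa_N}$ times the Gaussian free field. For any other dimer model of Lemma \ref{flux} with $d=2$, the limit is a free field in suitable linear coordinates. Such models are rough for large $N$ even if they are gaseous, in the sense of \cite{KOS}, at $N=1$.

\subsection{The threshold depends on the weights}

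Fix any $N$. On $\Z^d$ give weight $1$ to the edges of a periodic perfect matching $M$, and weight $t<1$ to the other edges. Lift $M$ to the blow-up and superimpose a random matching. Consider a noncontractible alternating cycle with $l$ random edges. It contains at least $l/N$ edges of weight $t$, so by switching along it we see that it is present with probability at most $t^{l/N}$. There are at most $CNn^d(2dN)^l$ such cycles, and $l\ge n/2$.

For small $t$, the flux therefore equals that of the lifted $M$ with probability tending to one. So conclusion (ii) fails, and no $N_0$ works for all weights.

\subsection{A tile set without a Gaussian limit}

Allow only horizontal dimers in $\Z^2$, with $N$ even. Along a row of length $2n$ the counts alternate between $a$ and $N-a$, with weight $(a!(N-a)!)^{-n}$. In the limit taken in \cite{KP}, each row has a nondegenerate Gaussian mode. But for fixed $N$ and $n\to\infty$, all counts equal $N/2$ with probability tending to one. So some hypothesis such as flux type is needed for a nondegenerate limit.

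\section{Further directions}

\begin{enumerate}
\item Can one take $N_0=1$ for uniform dimers on $\Z^3$?
\item We used powers of $2$ in order to have congruent blocks. Extend Theorem \ref{main} to all tori, and to domains with the curved limit shapes of \cite{KW}.
\item Do defects in the multiplicities interact, at fixed $N$, through the Coulomb potential associated with $\Sigma_N$?
\end{enumerate}

\section{Appendix: Interpolating the Poisson weights}

We apply the following lemma with $\lambda=Nw_t$ and $\omega_t(z)=\omega(\sqrt Nz)$.

\begin{lemma}\label{interp}
Let $\varkappa\ge2$. There are $\theta_0<1$ and $C$ such that, for all large $\lambda$, some entire function $\omega$, real on $\R$, satisfies
$$1+\omega(l-\lambda)=\sqrt{2\pi\lambda}\,e^{(l-\lambda)^2/2\lambda}\,\frac{e^{-\lambda}\lambda^l}{l!}$$
for integers $0\le l\le\varkappa\lambda$, satisfies $1+\omega(l-\lambda)=0$ for all other integers $l$, and obeys
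$$|\omega(z)|\le C\lambda^{-1/2}\exp\big(\theta_0(\Re z)^2/2\lambda+C(\Im z)^2/\lambda\big).$$
\end{lemma}

\begin{proof}
Let $1+g(z)$ be the right side of the first formula at $l=\lambda+z$, with $l!=\Gamma(l+1)$. Stirling's formula gives $\log(1+g(z))=O((1+|z|)/\lambda+|z|^3/\lambda^2)$ for $|z|\le\lambda/2$. So for a small $\delta>0$,
$$|g(z)|\le C\lambda^{-1/2}e^{|z|^2/32\lambda}\qquad(|z|\le\delta\lambda).$$
Let $p$ be the Taylor polynomial of $g$ of degree $s=\lfloor\delta^2\lambda/32\rfloor$. Apply Cauchy's estimate on the circle of radius $\min(2|z|,\delta\lambda)$, using $x^s\le e^{sx^2}$ when $x=2|z|/\delta\lambda\ge1$. This gives $|p(z)|\le C\lambda^{-1/2}e^{|z|^2/4\lambda}$ for all $z$. Cauchy's estimate also gives $|g-p|\le Ce^{-\delta^2\lambda/32}$ for $|z|\le e^{-2}\delta\lambda$.

Put $z_l=l-\lambda$. For $0\le l\le\varkappa\lambda$,
$$e^{-\lambda}\lambda^l/l!\le\exp(-l\log(l/\lambda)+l-\lambda)\le e^{-z_l^2/2\varkappa\lambda}.$$
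Choose $1-1/\varkappa<\theta'<\theta_0<1$. Let $d_l$ be the prescribed value of $\omega(z_l)$ minus $p(z_l)$. Treating $|z_l|\le e^{-2}\delta\lambda$ and its complement separately, we get $|d_l|\le Ce^{-c\lambda}e^{\theta'z_l^2/2\lambda}$ for all integers $l$. Define
$$\omega(z)=p(z)+\sum_{l\in\Z}d_l\,\frac{\sin\pi(z-z_l)}{\pi(z-z_l)}\,e^{-M(z-z_l)^2/\lambda}.$$
This function takes the prescribed values. For a large constant $M$ we have $\theta'z_l^2/2\le\theta_0x^2/2+(M-1)(x-z_l)^2$ for all real $x$. So the sum is at most
$$C\sqrt\lambda\exp\big(-c\lambda+\pi|\Im z|+\theta_0(\Re z)^2/2\lambda+M(\Im z)^2/\lambda\big).$$
The bound follows from $\pi|\Im z|\le c\lambda/2+C(\Im z)^2/\lambda$.
\end{proof}

\end{document}
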